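\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\hk}{\mathsf{p}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\ad}{\mathrm{ad}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}

\title{The Yang--Mills measure on closed surfaces as a\\ universal scaling limit at optimal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that lattice gauge fields on any closed oriented surface, with any compact connected structure group, converge in law to the Yang--Mills measure in $\cC^{-\varepsilon}$ for every $\varepsilon>0$, after a change of gauge. The convergence holds on the whole surface. It applies to the Wilson, Manton and Villain actions, on Morse lattices and on geodesic triangulations of arbitrary shape. Dang and Nohra had obtained convergence in $\cC^{-5/2-\varepsilon}$ away from a point, in the Morse gauge.

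For an action with a moment of order $p>2$ we obtain convergence in $\cW^{-\varepsilon,p}$, and the resulting H\"older exponent $-2/p$ is sharp. The limit has the logarithmic regularity of the Gaussian free field, and no gauge improves it. A counterexample shows that the geometric assumption on the lattices cannot be dropped.

\medskip\noindent
Keywords: Besov spaces, gauge fixing, holonomy, lattice gauge theory, random connections, scaling limit, universality, Yang--Mills measure.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Sigma$ be a closed connected oriented surface with a smooth area form $\sigma$. Let $G$ be a compact connected group of unitary matrices, of dimension $d\geq1$, with an invariant scalar product on its Lie algebra $\g$. Euclidean Yang--Mills theory is the study of the formal probability measure
\[
\frac1Z\exp\Big(-\frac12\|\dd A+A\wedge A\|^2_{L^2(\sigma)}\Big)\,\dd A
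\]
on connections, taken modulo the gauge transformations $A^g=g^{-1}Ag+g^{-1}\dd g$. Its basic observables are the holonomies $\Hol(A,c)$, obtained by solving $\dot y=yA(\dot c)$, $y_0=1$, along a path $c$.

The Wiener measure shows what a complete description of such a measure looks like. Donsker's theorem says that it is the limit of a large class of random walks. Lamperti's theorem \cite{Lam} relates the H\"older topologies of this convergence to the moments of the steps. L\'evy's modulus of continuity gives the exact regularity of the limit. We prove counterparts of these three statements for the Yang--Mills measure on $\Sigma$.

The law of the holonomies is known from the work of Migdal \cite{Mig}, Driver \cite{Dri}, Sengupta \cite{Sen} and L\'evy \cite{Lev03}. Lemoine and Nohra \cite{LN} recently proved universality at this level for a very general class of actions.

A random distributional connection of regularity $\cC^{-\varepsilon}$ was first constructed by Chevyrev \cite{Che}, on the flat torus and for simply connected $G$. On the flat torus again, Chevyrev and Shen \cite{CS} used the Langevin dynamic of \cite{CCHS} to prove universality, and to write the field as a free field plus a more regular term. Chevyrev, Klose and Mohamed \cite{CKM} reached the regularity $\cC^{-\varepsilon}$ on the unit square through the Coulomb gauge. They list the regularity theory on general compact surfaces as an open problem.

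On general surfaces, the known results use the Morse gauge. Dang and Nohra \cite[Theorem 1.1]{DN} proved that the Wilson, Manton and Villain models, on lattices built from a Morse function $f$, converge in $\cC_{\rm loc}^{-5/2-\varepsilon}$ away from the maximum of $f$. Away from finitely many curves they also converge in anisotropic spaces of regularity $(-\frac12^-,\frac12^-)$. The limit is constructed directly in $H^{-1-\varepsilon}_{\rm loc}$ in \cite{CDGRT} and is studied further in \cite{DN2}. The Morse gauge is of axial type, and in positive genus the field contains currents of integration along curves. A different gauge is therefore needed to reach $\cC^{-\varepsilon}$.

\subsection{Contribution of the paper}

\paragraph{Actions and lattices.}
We write $|\cdot|$ for the Hilbert--Schmidt norm, $\hk_t$ for the kernel of $e^{t\Delta/2}$ on $G$, and $\log g$ for the shortest logarithm, which is unique for almost every $g$. An \emph{action} is a family of probability measures $\mu_t=\rho_t\,\dd g$ on $G$, invariant under conjugation and inversion.

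\begin{definition}
Let $2<p<\infty$. An action satisfies $(H_p)$ if, as $t\to0$ and for all $v\in\g$,
\[
\int\langle v,\log g\rangle^2\dd\mu_t=t\langle v,v\rangle+o(t),\qquad
\int|\log g|^p\,\dd\mu_t=O(t^{p/2}),\qquad
\|\rho_t\|_\infty=O(t^{-d/2}).
\]
It satisfies $(H_\infty)$ if this holds for every finite $p$.
\end{definition}

Condition $(H)$ of \cite[Section 8]{DN} implies $(H_\infty)$. In particular the Wilson, Manton and Villain actions satisfy $(H_\infty)$.

A \emph{lattice} is a finite graph in $\Sigma$ with piecewise smooth edges, whose open faces are Lipschitz Jordan domains. Its mesh is the largest diameter of a face. It carries the Driver--Sengupta measure
\begin{equation}\label{DS}
\frac1Z\prod_{F}\rho_{\sigma(F)}(g_{\partial F})\prod_e\dd g_e .
\end{equation}
The same formula makes sense on any cellular graph, that is, one whose faces are discs. For $\rho_t=\hk_t$ it is invariant under subdivision. It then defines a law for the holonomies along any finite graph, which we call the \emph{Yang--Mills law}.

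An \emph{atlas} is a finite family of smooth charts $\phi_i:(-1,2)^2\to\Sigma$ such that the squares $Q_i=\phi_i((0,1)^2)$ cover $\Sigma$. A \emph{coordinate segment} is a compact horizontal or vertical segment in some $Q_i$. Rectangles always have horizontal and vertical sides.

\begin{definition}
A sequence of lattices $(\T_N)$ is \emph{tame} for an atlas if its mesh tends to $0$ and there is $k$ such that, for large $N$, the intersection of any face with any coordinate segment has at most $k$ components.
\end{definition}

Nothing is assumed about angles, aspect ratios or relative areas. Geodesic triangulations with vanishing mesh, for any fixed metric, are tame for a suitable atlas. So are the Morse lattices of \cite{DN}; see Lemma \ref{examples}.

A configuration on $\T_N$ has a canonical extension $\nabla_N$ to $\Sigma$. It is the connection with the given edge holonomies whose curvature in each face $F$ is covariantly constant and equal to $\log(g_{\partial F})\,\sigma/\sigma(F)$. This extension minimises the Yang--Mills action; compare \cite{LevNor}.

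\paragraph{A universal scaling limit.}
Fix one smooth principal $G$-bundle over $\Sigma$ in each isomorphism class. Convergence of pairs $(P_N,A_N)$ means that the bundles are eventually equal and that the connections converge. We write $\cW^{s,p}=B^s_{p,p}$ and $\cC^s=\cW^{s,\infty}$. Two distributional connections $A,B$ are \emph{gauge equivalent} if $\dd g=gB-Ag$ in local trivialisations, for a locally H\"older gauge transformation $g$.

\begin{thm}[Universal scaling limit at optimal regularity]\label{main}
Let $(\T_N)$ be tame for some atlas, and let the action satisfy $(H_p)$ with $2<p\leq\infty$. For large $N$ there are a random bundle $P_N$ and a continuous connection $A_N$ on $P_N$, isomorphic to $\nabla_N$, with the following properties.
\begin{enumerate}
\item The pair $(P_N,A_N)$ converges in law to a pair $(P,A)$ in $\cW^{-\varepsilon,p}(\Sigma)$ for every $\varepsilon>0$. Hence it converges in $H^{-\varepsilon}(\Sigma)$ and in $\cC^{-2/p-\varepsilon}(\Sigma)$.
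\item The holonomies of $A$ along coordinate segments are defined by Young integration, and those of $A_N$ converge to them jointly with $A_N$. On every finite graph made of coordinate segments, they have the Yang--Mills law up to gauge.
\item The law of $(P,A)$ depends neither on the action nor on the tame sequence. The limits obtained from two atlases can be coupled so as to be gauge equivalent.
\end{enumerate}
\end{thm}

If $G$ is simply connected, all bundles are trivial and the $A_N$ are $\g$-valued $1$-forms on $\Sigma$. In general the bundles are trivial away from a point. So, for the lattices and actions of \cite[Theorem 1.1]{DN}, we obtain $1$-forms with the same lattice holonomies as there, and the exponent $-\frac52-\varepsilon$ becomes $-\varepsilon$. The point removed in \cite{DN} is restored by letting the bundle be random; see \cite{Lev06} for the role of nontrivial bundles in the holonomy process. We do not revisit the anisotropic convergence of \cite{DN}, which is a property of the Morse gauge.

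The proof has three steps. We first show that the holonomy of $\nabla_N$ around a rectangle $R$ has size $\sqrt{\sigma(R)}$, uniformly in $N$ and $R$. The difficulty is that $R$ cuts faces into dependent pieces whose contributions do not commute. We handle this by switching on the faces in an order that produces a martingale. We then build a good gauge in each chart by averaging frames over smaller and smaller squares. Finally we glue the charts.

Several ingredients have earlier sources. Induction on scales and Young holonomies along coordinate lines come from \cite{Che}. Averaging group-valued maps goes back to Grove and Karcher \cite{GK}. The gluing follows the pattern of Uhlenbeck's compactness theorem \cite{Uhl}.

\paragraph{The exact regularity of the limit.}
Let $\Delta_j$ be the Littlewood--Paley blocks. We say that a distribution $B$ \emph{is $O(\sqrt j)$} if $\|\Delta_j(\chi B)\|_\infty=O(\sqrt j)$ for every smooth cut-off $\chi$, in local charts and trivialisations. We define $o(\sqrt j)$ in the same way. The planar Gaussian free field is $O(\sqrt j)$ and is not $o(\sqrt j)$.

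\begin{thm}[Exact regularity]\label{exact}
Almost surely, $A$ is $O(\sqrt j)$, and there is no nonempty open set on which $A$ is gauge equivalent to a connection which is $o(\sqrt j)$. In particular, no gauge puts $A$ in $B^0_{\infty,\infty}$, even locally.
\end{thm}

On the flat torus, the existence of an $O(\sqrt j)$ representative already follows from \cite{CS}.

\paragraph{Sharpness of the assumptions.}
One could hope that the moments play no role in the H\"older exponent, and that vanishing mesh is the only condition needed on the lattices. Both hopes fail.

\begin{proposition}\label{counter}
Let $\Sigma$ be the flat unit torus.
\begin{enumerate}
\item Let $G=U(1)$, $2<p<\infty$ and $0<\varepsilon<2/p$. There is an action satisfying $(H_p)$ for which the fields on the square lattices converge in $\cC^{-\varepsilon}$ in no gauge.
\item Let $G=SU(2)$, with the Villain action. There are a square $R$ and lattices with vanishing mesh for which the law of $\mathrm{Tr}\,\Hol(\nabla_N,\partial R)$ does not converge to its Yang--Mills law.
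\end{enumerate}
\end{proposition}

We do not treat surfaces with boundary, nor the endpoint $p=2$ under a Lindeberg condition.

\subsection{Structure of the paper}

Section \ref{s:lattice} gives examples of tame lattices and constructs $\nabla_N$. Section \ref{s:llt} proves a local limit theorem. Section \ref{s:est} contains the estimate on rectangles, and Section \ref{s:limit} identifies the limit of the holonomies. Section \ref{s:gauge} is deterministic and constructs the gauge. Theorem \ref{main} is proved in Section \ref{s:main}, and the optimality statements in Section \ref{s:opt}. The appendix lists the analytic facts (A1)--(A4) that we use.

\section{Lattice gauge fields as connections on the surface}\label{s:lattice}

\subsection{Examples of tame lattices}

\begin{lemma}\label{examples}
The following sequences are tame for some atlas:
\begin{enumerate}
\item lattices with vanishing mesh whose faces are geodesic polygons for a fixed smooth metric, and are either convex or have a bounded number of sides;
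\item the Morse lattices of \cite[Section 6]{DN}.
\end{enumerate}
Moreover, every atlas admits a tame sequence.
\end{lemma}

\begin{proof}
In the first case, use as local coordinates the polar angles around two nearby points. Coordinate segments are then geodesics in a convex ball. They meet a short geodesic side, or a small convex face, in a connected set.

A Morse lattice has vanishing mesh. Its faces have at most four sides, which lie on level sets and gradient lines of the Morse function. In a flow box adapted to these two foliations, the sides are horizontal or vertical. In a Morse chart the metric used in \cite{DN} is Euclidean, so the sides are arcs of lines or conics. In both cases a side meets a coordinate segment in at most two components.

For the last claim we use Thurston's jiggling argument \cite{Thu}. Take geodesic triangulations with edge lengths comparable to $\delta\to0$ and angles bounded below. Move the vertices one at a time, by at most $c\delta$, so that every edge makes an angle at least $c'$ with every coordinate direction. Each vertex has to avoid a bounded number of sectors of aperture $O(c')$, which is possible for $c'\ll c$. For small $\delta$, each edge then meets each coordinate segment at most once.
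\end{proof}

\subsection{Filling the faces}

A \emph{profile} is a family $\omega=(\omega_F)$ of bounded nonnegative $2$-forms, with $\omega_F$ carried by $F$ and of integral $1$. It is \emph{smooth} if each $\omega_F$ is smooth and supported in the interior of a closed disc $K_F\subset F$.

Let $\omega$ be smooth. The lattice is a deformation retract of $\Sigma\setminus\bigcup K_F$, so a configuration defines a flat connection on this set. Put $X_F=\log g_{\partial F}$ and choose a primitive $\alpha_F$ of $\omega_F$ on $F$. On the annulus $F\setminus K_F$, the flat connection is isomorphic to $\alpha_FX_F$, because the monodromies agree. Gluing gives a smooth bundle with a smooth connection $\nabla^\omega$. It is unique up to isomorphism, since the centraliser of $g_{\partial F}$ fixes $X_F$. We regard $X_F$ as a parallel section of the adjoint bundle over $\overline F$.

For any other profile $\omega'$, set
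\begin{equation}\label{profile}
\nabla^{\omega'}=\nabla^\omega+\sum_F\beta_FX_F,\qquad \dd\beta_F=\omega'_F-\omega_F,\qquad \beta_F=0\text{ on }\partial F .
\end{equation}
By Bogovskii's theorem \cite{Bog}, on a bounded Lipschitz domain the divergence has a bounded right inverse from mean-zero $L^3$ functions to $W^{1,3}_0$. Hence we can take $\beta_F$ continuous, with $\|\beta_F\|_\infty\leq C_F\|\omega_F'-\omega_F\|_{L^3}$. Different choices differ by a gauge transformation of the form $\exp(f_FX_F)$ on each face.

The connection $\nabla_N$ corresponds to the profile $\sigma/\sigma(F)$. By \eqref{profile}, it is a uniform limit of connections with smooth profiles satisfying
\begin{equation}\label{two}
\omega_F\leq2\sigma/\sigma(F).
\end{equation}
For a smooth connection, $|\Hol(\partial R)-1|$ is at most the integral over $R$ of the norm of the curvature. So, with a constant depending on $N$,
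\begin{equation}\label{crude}
|\Hol(\nabla_N,\partial R)-1|\leq C_N\,\sigma(R)\quad\text{for every rectangle }R.
\end{equation}

\subsection{Changing the graph}

The next lemma is a form of Migdal's subdivision invariance. Edge holonomies are read in independent uniformly distributed frames above the vertices.

\begin{lemma}\label{change}
Let $\omega$ be smooth. Let $\Gamma$ be a cellular graph which avoids the discs $K_F$ and has at least one of them in each face $f$. Let $\nu_f$ be the convolution of the $\rho_{\sigma(F)}$ with $K_F\subset f$. Then $\prod_f\nu_f(g_{\partial f})\,\dd g$ has total mass $Z_N$, the constant in \eqref{DS}. If $Z_N>0$, its normalisation is the law of the holonomies of $\nabla^\omega$ along $\Gamma$.
\end{lemma}

\begin{proof}
After a small isotopy, which does not affect flat holonomies, $\Gamma$ and $\T_N$ have a common cellular refinement $\Lambda$ avoiding the discs. Give a face of $\Lambda$ the weight $\rho_{\sigma(F)}*\hk_s$ if it contains $K_F$, and the weight $\hk_s$ if it contains no disc.

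Integrating out an edge between two faces convolves their weights. Removing a pendant edge or a bivalent vertex changes nothing. Hence, as $s\to0$, the marginals on $\T_N$ and on $\Gamma$ converge to the two unnormalised measures in the statement.

If we bound one weight $\rho_{\sigma(F)}*\hk_s$ by $\|\rho_{\sigma(F)}\|_\infty$, the conjugacy classes of the other face holonomies become independent, with laws given by their weights. So under any limit point of the measures on $\Lambda$, faces without a disc have trivial holonomy. Both marginals thus come from one flat connection on $\Sigma\setminus\bigcup K_F$.
\end{proof}

\section{A local limit theorem}\label{s:llt}

Until Section \ref{s:main}, the action satisfies $(H_p)$ for a finite $p>2$. The next result should be compared with \cite[Section 7]{DN} and \cite{LN}, where a Fourier decay or summability condition is assumed. Here the bound on the density is enough, and the times need not be comparable.

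\begin{proposition}\label{llt}
Let $(t_{N,i})_i$ be finite families of positive numbers with $\max_it_{N,i}\to0$ and $T_N=\sum_it_{N,i}\to T>0$. Then the convolution of the $\rho_{t_{N,i}}$ converges uniformly to $\hk_T$.
\end{proposition}

\begin{proof}
Let $\pi$ be the irreducible representation with highest weight $\lambda$, dimension $d_\lambda$ and Casimir number $c_2(\lambda)$. Then $\int\pi\,\dd\mu_t$ is a real scalar $m_t(\lambda)$. Taylor's formula gives $m_t(\lambda)=1-tc_2(\lambda)/2+o(t)$, so each Fourier coefficient converges. We claim that, for small $t$ and all $\lambda\neq0$,
\begin{equation}\label{gap}
|m_t(\lambda)|\leq1-c\min(1,t\|\lambda\|^2).
\end{equation}

Let $v$ be a unit highest weight vector. Choose a unit vector $Y\in\g$ with $\pi(e^{sY})v=e^{is\|\lambda\|}v$. Fix a sign and let $E=\{g:\|\pi(g)v\mp v\|<\eta\}$. If $ge^{sY}$ and $ge^{s'Y}$ both lie in $E$, then $|e^{is\|\lambda\|}-e^{is'\|\lambda\|}|<2\eta$. Thus the proportion of $s\in[0,r]$ with $ge^{sY}\in E$ is at most $C\eta(1+1/(r\|\lambda\|))$. Integrate over $g$ in the ball $B_{2r}$ around $1$ to get
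\[
\mathrm{Haar}(E\cap B_r)\leq Cr^d\eta\big(1+1/(r\|\lambda\|)\big).
\]
Take $r=M\sqrt t$, with $M$ so large that $\mu_t(B_r^c)\leq\frac14$, and then $\eta=c\min(1,\sqrt t\|\lambda\|)$. For small $c$ the density bound gives $\mu_t(E)\leq\frac12$. Hence $2(1\mp m_t(\lambda))=\int\|\pi(g)v\mp v\|^2\dd\mu_t\geq\eta^2/2$, which is \eqref{gap}.

By Plancherel's formula, $\sum d_\lambda^2m_t(\lambda)^2=\|\rho_t\|_2^2\leq Ct^{-d/2}$. Therefore
\[
\sum_{\|\lambda\|>L}d_\lambda^2|m_t(\lambda)|^{T_N/t}\leq\sum_{\|\lambda\|>L}d_\lambda^2e^{-cT_N\|\lambda\|^2}+Ct^{-d/2}(1-c)^{T_N/t-2}.
\]
The arithmetic--geometric mean inequality gives $\prod_i|m_{t_i}|\leq\sum_i(t_i/T_N)|m_{t_i}|^{T_N/t_i}$, where $t_i=t_{N,i}$. So the tails of the character expansions are uniformly small for large $L$ and $N$.
\end{proof}

By Lemma \ref{change} for a fixed graph, with discs $K_F$ chosen to avoid it, $Z_N$ has a positive limit. So \eqref{DS} is well defined for large $N$.

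\section{Technical estimates on holonomies}\label{s:est}

We fix a chart and identify its domain with $(-1,2)^2\subset\R^2$. The sequence $(\T_N)$ is tame, and $N$ is large. The goal of this section is the following bound.

\begin{proposition}\label{rect}
For every rectangle $R\subset[0,1]^2$,
\[
\E\,|\Hol(\nabla_N,\partial R)-1|^p\leq C\sigma(R)^{p/2},
\]
where $C$ depends neither on $N$ nor on $R$.
\end{proposition}

\subsection{Reduction to the plane}

Consider finitely many faces in $\R^2$, with a smooth profile. A \emph{system of lassos} is obtained by joining a base point to the discs $K_F$ by disjoint arcs. The \emph{free law} is the law of the connection on $\R^2$ which is flat outside the discs, has independent lasso holonomies with laws $\mu_{\sigma(F)}$, and is filled in as above. We consider it up to isomorphism.

By Artin's theorem \cite{Art}, two systems of lassos differ by a sequence of moves $(a,b)\mapsto(aba^{-1},a)$ and their inverses. These moves take independent conjugation-invariant variables to independent variables with the same laws. So the free law does not depend on the system; see \cite{Gab} for a systematic use of this fact. In particular, the holonomy around a Jordan curve avoiding the discs is conjugate to a product of independent variables, one for each enclosed disc.

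\begin{lemma}\label{dom}
Let $\omega$ be smooth. There is a family of faces contained in the chart, including all those which meet $[0,1]^2$, such that over the latter the law of $\nabla^\omega$ is at most $C$ times the free law of the family. The constant $C$ depends neither on $N$ nor on $\omega$.
\end{lemma}

\begin{proof}
Push $\partial[-\frac12,\frac32]^2$ off the discs $K_F$ by diffeomorphisms supported in the faces. Take the faces whose discs are enclosed by the resulting Jordan curve. Draw their lassos as simple loops inside this curve, and add loops outside it to obtain a cellular graph with exactly one further face $f_0$. By Lemma \ref{change}, the lasso holonomies have density at most $\|\nu_{f_0}\|_\infty/Z_N$ with respect to the product law. This is bounded by Proposition \ref{llt}.
\end{proof}

\subsection{A martingale inequality}

\begin{lemma}\label{mart}
Let $X_1,\dots,X_n$ be adapted to a filtration $(\mathcal F_m)$. Assume that $X_m$ is independent of $\mathcal F_{m-1}$ and has the law of $\log g$ under $\mu_{t_m}$, where the $t_m$ are small and $\sum t_m\leq\sigma(\Sigma)$. Let $H_0\in G$ be $\mathcal F_0$-measurable, and
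\[
H_m=\Big(\prod_{j=1}^{4k}\exp(L_{m,j}X_m)\Big)H_{m-1}.
\]
Here $L_{m,j}$ and $L'_{m,j}$ are $\mathcal F_{m-1}$-measurable endomorphisms of $\g$, of norm at most $2$, and $\prod_j\exp(L'_{m,j}X)=1$ for all $X\in\g$. Put $\epsilon_m=\sum_j\|L_{m,j}-L'_{m,j}\|$. Then
\[
\|H_n-H_0\|_{L^p}^2\leq C\sum_mt_m\|\epsilon_m\|_{L^p}^2 .
\]
\end{lemma}

\begin{proof}
The function $\Psi(X)=\prod_j\exp(L_{m,j}X)-\prod_j\exp(L'_{m,j}X)$ vanishes at $0$. Its first two derivatives are $O(\epsilon_m)$ on bounded sets. Since $H_m-H_{m-1}=\Psi(X_m)H_{m-1}$ and $X_m$ is symmetric,
\[
|H_m-H_{m-1}|\leq C\epsilon_m|X_m|,\qquad \big|\E[H_m-H_{m-1}\mid\mathcal F_{m-1}]\big|\leq C\epsilon_mt_m .
\]
The Burkholder and Minkowski inequalities bound the squared $L^p$ norm of the martingale part by $C\sum t_m\|\epsilon_m\|^2_{L^p}$. The Cauchy--Schwarz inequality gives the same bound for the predictable part.
\end{proof}

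\subsection{Switching on the faces}\label{ss:switch}

Let $D\subset(0,1)^2$ be a closed rectangle or a coordinate segment. We construct the free law of Lemma \ref{dom} in a way adapted to $D$. Let $B_0$ be a smooth connection form on $\R^2$ with the free law of the faces contained in $D$. If there are none, take $B_0=0$. Number the other faces $F_1,\dots,F_n$ so that $\max_{\overline{F_m}}\mathrm{dist}(\cdot,D)$ is nondecreasing, and put $t_m=\sigma(F_m)$.

Let $z_m\in\partial F_m$ attain this maximum. Let $\ell_m$ be the ray which starts at $z_m$ and points away from the nearest point of $D$. The distance to $D$ increases strictly along $\ell_m$. So $\ell_m$ avoids $D$, the face $F_m$ and all earlier faces. Choose a thin simply connected neighbourhood $O_m$ of $\overline{F_m}\cup\ell_m$ which avoids the earlier discs.

Join $K_{F_m}$ to $z_m$ by an arc in $F_m$. There is a smooth real $1$-form $\alpha_m$ with $\dd\alpha_m=\omega_{F_m}$, supported as close as we wish to the union of this disc, this arc and $\ell_m$. We take its support inside $O_m$, meeting $D$ only within $F_m$, and meeting $\partial F_m$ only near $z_m$.

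Let $X_m$ be the logarithm of a new independent variable with law $\mu_{t_m}$. The connection $B_{m-1}$ is flat on $O_m$. So $X_m$, placed at $z_m$, extends to a parallel section $\widetilde X_m$ over $O_m$. Define
\[
B_m=B_{m-1}+\alpha_m\widetilde X_m .
\]
This adds $\omega_{F_m}\widetilde X_m$ to the curvature. Draw the earlier lassos outside $O_m$. Their holonomies do not change, and the new lasso has holonomy $\exp X_m$, conjugated by a function of $B_{m-1}$. By induction, $B_m$ has the free law of the faces switched on so far.

Let $c$ be a path in $D$ which meets $F_m$ in successive arcs $I_1,\dots,I_r$, called \emph{chords}. Variation of constants gives
\begin{equation}\label{insert}
\Hol(B_m,c)=\Big(\prod_{j=1}^r\exp(\theta_jM_jX_m)\Big)\Hol(B_{m-1},c),\qquad\theta_j=\int_{I_j}\alpha_m .
\end{equation}
Here $M_jX_m$ is the value of $\widetilde X_m$ at any point of $I_j$, transported back along $c$ by $B_{m-1}$. Thus $M_j$ is an isometry of $\g$ determined by $B_{m-1}$.

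If a chord is simple and has both ends on $\partial F_m$, it cuts off a subdomain of $F_m$ on whose remaining boundary $\alpha_m$ vanishes. Stokes' formula then gives $|\theta_j|\leq1$.

\subsection{Proof of Proposition \ref{rect}}

By approximation and Lemma \ref{dom}, it is enough to treat $R\subset(0,1)^2$ under the free law, for a smooth profile satisfying \eqref{two}. If $R$ lies in one face $F$, the holonomy is conjugate to $\exp(X_F\int_R\omega_F)$ and the bound is clear. Otherwise we parametrise $\partial R$ from a point of the lattice, and use Section \ref{ss:switch} with $D=R$.

Let $\mathcal L_m$ consist of $\partial R$ and of the following Jordan curves: a subarc of the parametrised boundary, closed up by a crosscut of $R$ which lies, with its endpoints, in a face $F_l$ with $l>m$. These families decrease with $m$. Put
\[
y_m=\sup_{c\in\mathcal L_m}\|\Hol(B_m,c)-1\|_{L^p}^2 .
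\]
For $c\in\mathcal L_0$, the holonomy of $B_0$ is conjugate to a product of independent variables whose times add up to at most $\sigma(R)$. Lemma \ref{mart} with $L'=0$ gives $y_0\leq C\sigma(R)$.

Let $m\geq1$ and $c\in\mathcal L_m$. The boundary $\partial R$ has at most $4k$ chords in $F_m$. Group them into \emph{blocks}, according to the component of $F_m\cap R$ which contains them. Disjoint path-connected subsets of a disc cannot have interlaced boundary points. So the blocks form a noncrossing partition. For the same reason, the chords of $c$ form a union of complete blocks. We need two facts about a block $b$, with first chord $j_b$.
\begin{itemize}
\item By Stokes' formula, $\Theta_b=\sum_{j\in b}\theta_j$ is the integral of $\omega_{F_m}$ over the corresponding component.
\item For $j\in b$ with $j\ne j_b$, follow $\partial R$ from $I_{j_b}$ to $I_j$ and return inside that component. This gives a loop $c_j\in\mathcal L_{m-1}$. Since $\widetilde X_m$ is parallel on $F_m$, we have $\|M_j-M_{j_b}\|\leq C|\Hol(B_{m-1},c_j)-1|$.
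\end{itemize}

Set $L_j=\theta_jM_j$. Set $L_j'=\theta_jM_{j_b}$ for $j\in b\setminus\{j_b\}$, and $L'_{j_b}=(\theta_{j_b}-\Theta_b)M_{j_b}$. Within a block, the factors $\exp(L_j'X)$ commute and have product $1$. A noncrossing partition always has a block of consecutive indices. Removing such blocks one at a time shows that $\prod_j\exp(L_j'X)=1$. So Lemma \ref{mart} applies to \eqref{insert}, with
\[
\|\epsilon_m\|_{L^p}\leq\int_R\omega_{F_m}+C\sqrt{y_{m-1}} .
\]
By \eqref{two}, $\sum_mt_m(\int_R\omega_{F_m})^2\leq2\sigma(R)$. Applying the lemma to the first $m$ steps gives
\[
y_m\leq C\sigma(R)+C\sum_{l\leq m}t_l\,y_{l-1}.
\]
The discrete Gronwall inequality yields $y_n\leq Ce^{C\sigma(\Sigma)}\sigma(R)$. \qed

\section{Scaling limit of the holonomies}\label{s:limit}

\subsection{Limit in law}

\begin{proposition}\label{fdd}
Let $\Gamma_0$ be a finite graph whose edges are coordinate segments. The holonomies of $\nabla_N$ along $\Gamma_0$ converge in law to the Yang--Mills law.
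\end{proposition}

\begin{proof}
We may replace $\nabla_N$ by $\nabla^\omega$, for a smooth profile depending on $N$. Complete $\Gamma_0$ to a cellular graph $\Gamma$. Let $\omega'$ be a smooth profile supported in small discs which avoid $\Gamma$. Since the mesh tends to $0$, the faces whose small discs lie in a face $f$ of $\Gamma$ have total area tending to $\sigma(f)$. By Lemma \ref{change} and Proposition \ref{llt}, the claim holds for $\nabla^{\omega'}$.

We compare the two connections through \eqref{profile}, with $\beta_F$ smooth and, after enlarging $K_F$, supported in $K_F$. By Stokes' formula, $\beta_F$ has integral at most $1$ in absolute value along any crosscut of $F$.

For large $N$, a face contains at most one vertex of $\Gamma$ and no whole edge. If it contains a vertex, add to $\beta_F$ the differential of a function in $C_c^\infty(F)$, so that its integral vanishes along one chord issuing from that vertex. Any other chord from the vertex forms a crosscut with this one. So the integral of $\beta_F$ along every chord of $\Gamma$ is bounded by $1$.

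Fix an edge $e$ of $\Gamma_0$ and apply Section \ref{ss:switch} with $D=e$, adjusting the $\alpha_m$ in the same way. Here $B_0=0$. Put $B_m'=B_m+\sum_{l\leq m}\beta_{F_l}\widetilde X_l$. Since $B'_{m-1}=B_{m-1}$ on $O_m$, formula \eqref{insert} also holds for $B_m'$, with $\alpha_m+\beta_{F_m}$ in place of $\alpha_m$. Only the faces meeting $e$ contribute. Apply Lemma \ref{mart} with $L'=0$ to both sequences. The distance between the two holonomies is gauge invariant, so Lemma \ref{dom} gives
\[
\|\Hol(\nabla^{\omega},e)-\Hol(\nabla^{\omega'},e)\|^2_{L^p}\leq C\sum_{F\cap e\neq\emptyset}\sigma(F)\longrightarrow0. \qedhere
\]
\end{proof}

\subsection{Tightness in an axial frame}

Fix a chart, a point $(x_0,y_0)\in(0,1)^2$ and a uniformly distributed frame above it. Transport this frame by $\nabla_N$ along the line $y=y_0$ and then along all vertical lines. This gives the \emph{axial frame} $s_N$ over $[0,1]^2$. Let $W_N(x,y)$ be the holonomy from $(x_0,y)$ to $(x,y)$ in this frame.

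We extend any continuous $W:[0,1]^2\to G$ to an even and $2$-periodic function of each variable. Norms are taken on $\R^2/2\mathbb Z^2$. For $R=[x,x']\times[y,y']$, put
\[
h(R)=|W(x,y)^{-1}W(x',y)-W(x,y')^{-1}W(x',y')|,\qquad h^*(R)=\sup_{R'\subset R}h(R').
\]
For $W=W_N$ and $R\subset[0,1]^2$, we have $h(R)=|\Hol(\nabla_N,\partial R)-1|$. The function $h$ is subadditive when a rectangle is cut in two. Let $S(z,r)$ be the closed square with centre $z$ and side $2r$, and define
\[
\kappa_n(z)=h^*(S(z,4\cdot2^{-n})),\qquad K_p(W)=\sup_{n\geq1}\frac{2^n}{n}\|\kappa_n\|_p,\qquad
o_n(W)=\sup_{|z-z'|_\infty\leq8\cdot2^{-n}}|W(z)-W(z')| .
\]

\begin{proposition}\label{tight}
The sequence $W_N$ converges in law for the uniform topology, and $\E K_p(W_N)^p$ is bounded.
\end{proposition}

\begin{proof}
Up to endpoints, an interval is a union of dyadic intervals with at most two in each generation. Let $\mathcal D_{m,n}(R)$ be the subdivision of $R$ into $2^m\times2^n$ equal rectangles. Then
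\begin{equation}\label{chain}
h^*(R)\leq4\sum_{m,n\geq0}\ \max_{R'\in\mathcal D_{m,n}(R)}h(R').
\end{equation}
By Proposition \ref{rect}, the general term has $L^p$ norm at most $C|R|^{1/2}2^{-(m+n)(1/2-1/p)}$. Hence $\E h^*(R)^p\leq C|R|^{p/2}$. Applied to squares, this gives $\E\|\kappa_n\|_p^p\leq C2^{-np}$, and so the bound on $K_p$. Applied to $O(2^n)$ horizontal and vertical strips, it gives $\E\,o_n(W_N)^p\leq C2^{n(1-p/2)}$, and so tightness. Proposition \ref{fdd} identifies the limit.
\end{proof}

\begin{lemma}\label{modulus}
Let $W$ be the limit of $W_N$. There is $c>0$ such that, almost surely:
\begin{enumerate}
\item there is $K<\infty$ with $h(R)\leq K\sqrt{|R|\log(e/|R|)}$ for all $R\subset[0,1]^2$;
\item every dyadic square contains, for all large $n$, a square $R$ of side $2^{-n}$ with $h(R)\geq c2^{-n}\sqrt n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Bound the weight of the outer face in \eqref{DS} by a constant, as in Lemma \ref{dom}. For the cells $R$ of a grid, the joint law of the $h(R)$ is then at most $C$ times that of variables $|g_R-1|$, where the $g_R$ are independent with densities $\hk_{\sigma(R)}$. Recall that $t^{d/2}\hk_t(g)$ lies between $ce^{-C|g-1|^2/t}$ and $Ce^{-c|g-1|^2/t}$ for bounded $t$.

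The upper bound and the Borel--Cantelli lemma give $h\leq K2^{-(m+n)/2}\sqrt{1+m+n}$ on $\mathcal D_{m,n}([0,1]^2)$. Decomposing a rectangle into dyadic ones proves the first claim.

For small $c$ and large $n$, a square of side $2^{-n}$ has $|g_R-1|\geq c2^{-n}\sqrt n$ with probability at least $2^{-n}$. The probability that this fails for all such dyadic squares in a fixed one is at most $C(1-2^{-n})^{c'4^n}$, which is summable.
\end{proof}

\section{A gauge obtained by successive averaging}\label{s:gauge}

This section is deterministic. Let $W$ be continuous and extended as above. For $z=(x,y)$ and $z'=(x',y')$, let $T(z,z')=W(x,y)^{-1}W(x',y)$. This is the transport from $z$ to $z'$, first horizontally and then vertically. A direct computation gives
\begin{equation}\label{triangle}
|T(z,z')T(z',z'')-T(z,z'')|=h([x',x'']\times[y,y']).
\end{equation}

Let $\Pi$ be the nearest-point projection onto $G$ from a tubular neighbourhood in the space of matrices. It is smooth, and $\Pi(aMb)=a\Pi(M)b$ for $a,b\in G$. If $M$ is an average of elements of $G$ within distance $r$ of $1$, then $\Pi(M)=M+O(r^2)$.

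Fix a smooth even probability density $\varphi$ supported in $S(0,1)$, and put $\varphi_n=4^n\varphi(2^n\cdot)$. Starting from $u_{n_0}=1$ for some $n_0\geq1$, define
\begin{align*}
U_n(w,w')&=u_n(w)^{-1}T(w,w')u_n(w'),\\
\mathsf m_n(w)&=\Pi\Big(\int\varphi_n(w-w')U_n(w,w')\,\dd w'\Big),\qquad u_{n+1}=u_n\mathsf m_n .
\end{align*}
When $u=\lim u_n$ exists, we write $U=\lim U_n$ and $D_n^i(z)=2^n\big(U(z,z+2^{-n}\mathbf e_i)-1\big)$, where $(\mathbf e_1,\mathbf e_2)$ is the standard basis.

\subsection{Convergence in Sobolev spaces}

\begin{proposition}\label{gauge}
There is $\eta_0>0$, depending only on $G$ and $\varphi$, with the following property. Let $2<p<\infty$ and $K<\infty$, and give the set $\{W:o_{n_0}(W)\leq\eta_0,\ K_p(W)\leq K\}$ the uniform topology. On this set, $u_n$ converges uniformly to a function $u$, and $D^i_n$ converges in every $\cW^{-\varepsilon,p}$ to a $\g$-valued distribution $\sA_i$. Both limits depend continuously on $W$.
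\end{proposition}

\begin{proof}
\emph{Step 1: one averaging.} Put
\[
a_n(z)=\sup_{w,w'\in S(z,4\cdot2^{-n})}|U_n(w,w')-1|,\qquad e_n=\kappa_n+a_n^2,\qquad
b_n(w)=\int\nabla\varphi_n(w-w')U_n(w,w')\,\dd w'.
\]
Assume that $a_n$ is small. Fix $z$ and let $f=U_n(z,\cdot)$. By \eqref{triangle},
\[
U_n(w,w')=1+f(w')-f(w)+O(e_n(z))\quad\text{for }w,w'\in S(z,4\cdot2^{-n}).
\]
For $w,w'\in S(z,3\cdot2^{-n})$ it follows that
\begin{align*}
\mathsf m_n(w)&=1+\varphi_n*f(w)-f(w)+O(e_n(z)),\\
U_{n+1}(w,w')&=1+\varphi_n*f(w')-\varphi_n*f(w)+O(e_n(z)),\\
b_n(w)&=\nabla(\varphi_n*f)(w)+O(2^ne_n(z)).
\end{align*}
Eliminating $f$ gives
\begin{align}
U_{n+1}(w,w')&=1+\int_{[w,w']}b_n+O(e_n(z)),&&w,w'\in S(z,3\cdot2^{-n}),\label{rec1}\\
b_{n+1}(w)&=\varphi_{n+1}*b_n(w)+O(2^ne_n(z)),&&w\in S(z,2\cdot2^{-n}).\label{rec2}
\end{align}
Let $b_n^*(z)$ be the supremum of $|b_n|$ on $S(z,2\cdot2^{-n})$. Then
\[
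a_{n+1}\leq C2^{-n}b_n^*+Ce_n,\qquad b_{n+1}^*\leq\varphi_{n+1}*b_n^*+C2^ne_n,\qquad b^*_{n_0}\leq C2^{n_0}a_{n_0}.
\]
Convolution with $\varphi_{n+1}$ has norm $1$ on every $L^q$. So there is $C_0\geq1$ such that, for $1\leq q\leq\infty$,
\begin{equation}\label{rec3}
2^n\|a_n\|_q\leq C_02^{n_0}\|a_{n_0}\|_q+C_0\sum_{m=n_0}^{n-1}2^m\big(\|\kappa_m\|_q+\|a_m\|_\infty\|a_m\|_q\big).
\end{equation}

\emph{Step 2: decay of $a_n$.} We have $a_{n_0}\leq\eta_0$, and $\kappa_m\leq2\eta_0$ for $m\geq n_0$. Take $\eta_0\leq1/(24C_0^2)$, and so small that Step 1 applies whenever $a_n\leq4C_0\eta_0$. By induction, \eqref{rec3} gives $\|a_n\|_\infty\leq4C_0\eta_0$. So the construction never stops.

From now on, constants may depend on $n_0$, $K$ and $p$. We have $\kappa_{n+1}(z)\leq\kappa_n(z')$ for $z'\in S(z,2\cdot2^{-n})$. Hence
\[
\|\kappa_{n+1}\|_\infty\leq C2^{2n/p}\|\kappa_n\|_p\leq C2^{-\gamma n},\qquad\gamma=\tfrac12-\tfrac1p .
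\]
Let $s_n=\max_{m\leq n}2^{\gamma m}\|a_m\|_\infty$. Since $\sum_{j\geq1}2^{-j/2}\leq3$, inequality \eqref{rec3} gives $s_n\leq C+12C_0^2\eta_0s_n$. Thus $\|a_n\|_\infty\leq C2^{-\gamma n}$. This is summable, so Gronwall's inequality turns \eqref{rec3} into
\begin{equation}\label{rec4}
2^n\|a_n\|_q\leq C\Big(1+\sum_{m=n_0}^{n-1}2^m\|\kappa_m\|_q\Big).
\end{equation}
In particular $\|a_n\|_p\leq Cn^22^{-n}$.

\emph{Step 3: the connection form.} Since $|\mathsf m_n-1|\leq Ca_n$, the sequence $u_n$ converges, uniformly in the point and in $W$. For $|w|_\infty\leq2^{-n}$,
\begin{equation}\label{rec5}
|U(z,z+w)-1|\leq C\sum_{m\geq n}\big(a_m(z)+a_m(z+w)\big).
\end{equation}
Therefore $\|D_n^i\|_p\leq Cn^2$ and $2^{-n}\|D_n^i\|_\infty\leq C2^{-\gamma n}$.

The function $U$ is exactly multiplicative along horizontal and vertical lines. If $\tau$ is translation by $2^{-n-1}\mathbf e_i$, this reads
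\[
D^i_{n+1}-D^i_n=\tfrac12(1-\tau)D^i_{n+1}-2^{-n-2}D^i_{n+1}\,\tau D^i_{n+1}.
\]
For $0<\varepsilon<1$, the operator $1-\tau$ has norm $O(2^{-\varepsilon n})$ from $L^p$ to $\cW^{-\varepsilon,p}$. So the right side is $O(n^2(2^{-\varepsilon n}+2^{-\gamma n}))$ in $\cW^{-\varepsilon,p}$, and $D_n^i$ converges uniformly in $W$. Each $u_n$ depends continuously on $W$, and hence so do $u$, $D_n^i$ and $\sA_i$. Finally, the distance from $D_n^i$ to $\g$ is $O(2^{-n}|D_n^i|^2)$, which tends to $0$ in $L^p$.
\end{proof}

\subsection{A second order estimate}

We write $\sA=\sA_1\dd x+\sA_2\dd y$.

\begin{proposition}\label{second}
Let $W$ be as in Proposition \ref{gauge}.
\begin{enumerate}
\item If $\|\kappa_n\|_\infty=O(4^{-n})$, then $\sA$ is continuous and $U(z,z+t\mathbf e_i)=1+t\sA_i(z)+o(t)$.
\item If $\|\kappa_n\|_\infty=O(2^{-n}\sqrt n)$, then $\sA$ is $O(\sqrt j)$. It has line integrals in the sense of {\rm(A4)}, and its holonomy along a horizontal or vertical segment $[z,z']$ is $U(z,z')$.
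\end{enumerate}
\end{proposition}

\begin{proof}
Iterate \eqref{rec2}. The error made at step $m<n$ has size $O(2^m\|e_m\|_\infty)$, and it is then convolved with $\varphi_{m+2},\dots,\varphi_n$. On a square of side $8\cdot2^{-n}$, its oscillation is therefore $O(2^{m-n}2^m\|e_m\|_\infty)$. So $b_n$ oscillates by $O(2^n\zeta_n)$ on such a square, where
\[
\zeta_n=4^{-n}\Big(1+\sum_{m=n_0}^n4^m\|e_m\|_\infty\Big).
\]
By \eqref{rec1}, $U_{n+1}(w,w')=1+b_n(z)\cdot(w'-w)+O(\zeta_n)$. Taking $w=z$ and using that $\varphi$ is even, we get $\mathsf m_{n+1}=1+O(\zeta_n)$. Hence
\begin{equation}\label{taylor}
U(w,w')=1+b_n(z)\cdot(w'-w)+O\Big(\sum_{m\geq n}\zeta_m\Big),\qquad w,w'\in S(z,3\cdot2^{-n}).
\end{equation}

In the first case, \eqref{rec4} gives $a_n=O(2^{-n})$, so the error in \eqref{taylor} is $O(n4^{-n})$. Both $D_n^i$ and $D^i_{n+1}$ then equal $b_n\cdot\mathbf e_i+O(n2^{-n})$. Thus $b_n$ converges uniformly to $\sA$, and \eqref{taylor} gives the expansion.

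In the second case, \eqref{rec4} gives $a_n=O(n^{3/2}2^{-n})$. Put $v=Wu$, so that $U((x,y),(x',y))=v(x,y)^{-1}v(x',y)$. By \eqref{rec5}, $v$ is uniformly $\gamma$-H\"older in $x$ for every $\gamma<1$. The Young integral $I(x,y)=\int_0^xv^{-1}\dd_xv$ is therefore jointly continuous, and
\[
D_n^1(x,y)=2^n\big(I(x+2^{-n},y)-I(x,y)\big)+O(2^{-n/2}).
\]
So $\sA_1=\partial_xI$, and the horizontal holonomy is $U$.

The last display also says that $D_n^1$ is, up to a bounded error, the average of $\sA_1$ over a horizontal segment of length $2^{-n}$. The Fourier multiplier of this average does not vanish for $|\xi|<2\pi\cdot2^n$. Inverting it on the support of $\Delta_n$ gives $\|\Delta_n\sA_1\|_\infty\leq C\|\Delta_nD_n^1\|_\infty+C$.

Now $e_n=O(2^{-n}\sqrt n)$, and the error in \eqref{taylor} has the same size. So $D_n^1$ oscillates by $O(\sqrt n)$ on squares of side $2^{-n}$. The kernel of $\Delta_n$ has mean zero, so $\|\Delta_nD^1_n\|_\infty=O(\sqrt n)$. The vertical direction is identical, with $u$ in place of $v$.
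\end{proof}

\section{Proof of the main theorem}\label{s:main}

The construction below does not depend on $p$. By (A1), it is therefore enough to treat finite $p$.

\subsection{Control of the transition functions}

\begin{lemma}\label{trans}
Let $g$ be a locally H\"older $G$-valued solution of $\dd g=gB-Ag$ on an open subset of $\R^2$. If $A$ and $B$ are bounded in $\cW^{-\varepsilon,p}_{\rm loc}$ for every $\varepsilon>0$, then $g$ is bounded in $\cC^\gamma_{\rm loc}$ for every $\gamma<1-2/p$.
\end{lemma}

\begin{proof}
For a cut-off $\chi$ we have $\dd(\chi g)=(\chi g)B-A(\chi g)+g\,\dd\chi$. Let $\gamma=1-2/p-\varepsilon$ with $\varepsilon$ small. By (A1) and (A2),
\[
\|\chi g\|_{\cC^\gamma}\leq C\|\chi g\|_{\cW^{1-\varepsilon,p}}\leq C(1+\|\chi g\|_{\cC^{2\varepsilon}}).
\]
Taking $2\varepsilon$ below the H\"older exponent of $\chi g$ shows that all these norms are finite. Since $G$ is compact, interpolation gives $\|\chi g\|_{\cC^{2\varepsilon}}\leq C\|\chi g\|_{\cC^\gamma}^{2\varepsilon/\gamma}$. The bound follows as soon as $2\varepsilon<\gamma$.
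\end{proof}

\subsection{Convergence in the charts}

By Sard's theorem, we can choose one after the other countably many maximal coordinate lines, dense in both directions in each $Q_i$, such that lines of different charts cross transversally at finitely many points. Let $\mathcal Z$ be the set of all crossing points. The crossings between lines of $Q_i$ and lines of $Q_j$ are dense in $Q_i\cap Q_j$.

Choose independent uniform frames above $\mathcal Z$. Let $\xi_N$ be the collection of holonomies of $\nabla_N$ along the segments of these lines with endpoints in $\mathcal Z$. By Proposition \ref{fdd}, $\xi_N$ converges in law to a limit $\xi$, whose law depends neither on the action nor on the lattices.

In each $Q_i$, start the axial frame $s_N^i$ from the frame chosen at a crossing of two of its lines. This gives a function $W_N^i$. Its values at the crossings of the lines of $Q_i$ are fixed words in $\xi_N$. If $z\in\mathcal Z$ lies on a line of $Q_i$, then $s^i_N(z)$, read in the frame chosen at $z$, is a fixed word in $\xi_N$ and $W_N^i(z)$.

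Take any subsequence. By Proposition \ref{tight} and Skorokhod's theorem, we may extract a further one and assume that, almost surely,
\[
\xi_N\to\xi,\qquad W^i_N\to W^i\text{ uniformly},\qquad \sup_NK_p(W^i_N)<\infty .
\]
Each $W^i$ is a function of $\xi$. We shall show that $(P_N,A_N)$ converges almost surely to a fixed function of $\xi$. This implies convergence in law of the whole sequence.

Fix $\eta\leq\eta_0$ which is not an atom of any $o_n(W^i)$. For each function $W$, run the construction of Section \ref{s:gauge} from the first $n_0\geq1$ with $o_{n_0}(W)<\eta$. Almost surely, this index is the same for $W_N^i$ and $W^i$ when $N$ is large. By Proposition \ref{gauge}, $u_N^i\to u^i$ uniformly, and $\sA^i_N\to\sA^i$ in every $\cW^{-\varepsilon,p}$.

By \eqref{crude}, the first case of Proposition \ref{second} applies to $W_N^i$. Compare its expansion with that of the holonomy of the continuous connection $\nabla_N$ in a smooth frame. This shows that the frame $s_N^iu_N^i$ is $C^1$, and that $\sA^i_N$ is the connection form of $\nabla_N$ in this frame.

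Define $g_N^{ij}$ on $Q_i\cap Q_j$ by $s_N^ju_N^j=s^i_Nu^i_Ng_N^{ij}$. This is a $C^1$ cocycle, and
\begin{equation}\label{cocycle}
\dd g_N^{ij}=g_N^{ij}\sA_N^j-\sA^i_Ng_N^{ij}.
\end{equation}
It converges at a dense set of points of $\mathcal Z$. By Lemma \ref{trans}, it converges in $\cC^\gamma_{\rm loc}$ for every $\gamma<1-2/p$. The limit $g=(g^{ij})$ is a cocycle determined by $\xi$, and it satisfies \eqref{cocycle} by (A2).

\subsection{From the charts back to the surface}

Choose open squares $V_i\Subset Q_i$ which cover $\Sigma$, and a subordinate partition of unity $(\chi_i)$. Let $\delta$ be the uniform distance between cocycles on the sets $V_i\cap V_j$.

Consider the cocycles defined by smooth frames, over the $Q_i$, of our fixed bundles. They are $\delta$-dense among continuous cocycles. Indeed, every continuous bundle is isomorphic to one of the fixed bundles, and continuous frames can be approximated by smooth ones. Choose a dense sequence $(g_l)$ of such cocycles, each with its bundle and frames.

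Fix a small $\eta'>0$ which is not an atom of any $\delta(g,g_l)$. Let $l$ be the first index with $\delta(g_N,g_l)<\eta'$, and let $P_N$ be the corresponding bundle. Almost surely, for large $N$, this is the index that the same rule assigns to $g$. On $V_i$, put
\[
\psi^i_N=\Pi\Big(\sum_m\chi_m\,g_N^{im}g_l^{mi}\Big).
\]
Equivariance of $\Pi$ gives $g_N^{ij}\psi_N^j=\psi^i_Ng_l^{ij}$. The frames $s^i_Nu^i_N\psi_N^i$ therefore have transition functions $g_l$. They define a $C^1$ isomorphism onto $P_N$, and we let $A_N$ be the image of $\nabla_N$. It is a continuous connection.

By the chain rule and \eqref{cocycle}, its form on $V_i$ is
\begin{equation}\label{final}
(\sA_N^i)^{\psi^i_N}=\Xi^i_N+\sum_m\Xi_N^{im}\,\sA^m_N .
\end{equation}
The coefficients $\Xi$ are smooth functions of the point and of the values of $g_N$. For $m\neq i$, the linear map $\Xi_N^{im}$ vanishes outside the support of $\chi_m$. These coefficients converge in $\cC^\gamma_{\rm loc}(V_i)$. By (A2), $A_N$ converges in every $\cW^{-\varepsilon,p}(\Sigma)$ to a connection $A$ determined by $\xi$. This proves item 1 and the first sentence of item 3.

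By Lemma \ref{modulus}, the second case of Proposition \ref{second} applies to $W^i$. So $\sA^i$ is $O(\sqrt j)$. By Lemma \ref{trans}, used with arbitrarily large $p$, the limits $g^{ij}$ and $\psi^j$ are H\"older of every exponent below $1$. On $Q_i\cap V_j$, the connection $A$ is the gauge transform of $\sA^i$ by $g^{ij}\psi^j$. By (A4), it has line integrals.

The holonomy of $A$ along a coordinate segment of $Q_i$, from $z\in V_j$ to $z'\in V_m$, is thus
\[
(g^{ij}\psi^j)(z)^{-1}\,U^i(z,z')\,(g^{im}\psi^m)(z').
\]
The same formula holds for $A_N$, and each factor converges. Together with Proposition \ref{fdd}, this proves item 2.

Finally, consider two atlases. By Lemma \ref{examples}, some sequence of lattices is tame for their union. For this sequence and the Villain action, the two constructions give gauge equivalent connections $A_N$ and $A_N'$. The pair is tight. Along an almost surely convergent version of a subsequence, Lemma \ref{trans} and (A2) let us pass to the limit in the gauge equivalence. This completes item 3. \qed

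\section{Optimality}\label{s:opt}

\subsection{Proof of Theorem \ref{exact}}

The upper bound follows from the limit of \eqref{final}, Proposition \ref{second} and (A3).

For the lower bound, work on the event of Lemma \ref{modulus} for all charts. Suppose that $B$ is $o(\sqrt j)$ and gauge equivalent to $A$ near a closed dyadic square of some $Q_i$. By Lemma \ref{trans}, the gauge transformation is H\"older of every exponent below $1$. So $B$ has line integrals, and its holonomies around rectangles are conjugate to those of $A$. The function $\Phi(R)=\int_{\partial R}B$ is additive, and (A4) gives
\begin{equation}\label{flux}
|\Phi(R)|=h(R)+O((\mathrm{diam}\,R)^{3/2}).
\end{equation}

Fix $m$, and let $R$ be a subsquare of side $2^{-n}$. The average $\overline\Phi(R)=\int\varphi_{n+m}(w)\Phi(R+w)\,\dd w$ is the pairing of $B$ with first derivatives of $\mathbf 1_R*\varphi_{n+m}$. These derivatives are rescalings of fixed test functions of mean zero. Their $j$-th blocks have $L^1$ norm at most $C_m2^{-n}2^{-|j-n|}$. Hence $\overline\Phi(R)=o(2^{-n}\sqrt n)$ as $n\to\infty$, uniformly in $R$.

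For $|w|_\infty\leq2^{-n-m}$, the difference $\Phi(R+w)-\Phi(R)$ is a signed sum of the values of $\Phi$ on four rectangles of area at most $2^{-2n-m}$. By \eqref{flux} and the first part of Lemma \ref{modulus},
\[
\limsup_{n\to\infty}\ \sup_R\frac{h(R)}{2^{-n}\sqrt n}\leq CK2^{-m/2}.
\]
For large $m$, this contradicts the second part of that lemma. \qed

\subsection{The moment condition}

\begin{proof}[Proof of Proposition \ref{counter}, item 1]
Choose $\varepsilon p/2<\beta<1$. Put $s=t^{1-2\beta/p}$ and $\rho_t=(1-t^\beta)\hk_t+t^\beta\hk_s$. Since $t^\beta s^{p/2}=t^{p/2}$ and $t^\beta s=o(t)$, this action satisfies $(H_p)$.

On the square lattice of side $\ell$, we have $t=\ell^2$. Under the free law, each face has $|X_F|\geq\sqrt s$ with probability at least $ct^\beta$. A chart contains at least $c/t$ faces. By Lemma \ref{dom}, some face has this property with probability tending to $1$.

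The curvature is gauge invariant and has density $X_F/\ell^2$ on $F$. Testing it against a bump function in $F$ shows that its $\cC^{-1-\varepsilon}$ norm is at least $c\ell^{\varepsilon-1}\sqrt s=c\ell^{\varepsilon-2\beta/p}$, which tends to infinity. For $U(1)$, the curvature is a continuous map from $\cC^{-\varepsilon}$ to $\cC^{-1-\varepsilon}$. So the connections are tight in no gauge.
\end{proof}

\subsection{Lattices which are not tame}

We twist the lattice so that the halves of many independent faces acquire aligned curvatures. Identify $\mathfrak{su}(2)$ with $\R^3$, with the cross product as bracket and the standard scalar product. Another normalisation only changes the constants.

\begin{proof}[Proof of Proposition \ref{counter}, item 2]
\emph{Step 1: one block.} Cut a rectangle $S$ of area $t$ into $n$ equal horizontal strips $S_i$, taken as faces under the free law. Let $L$ be the left half of $S$. Together with the strips, it divides $S$ into $2n$ cells. Fix $n$ and let $t\to0$. The lassos around the two cells of $S_i$, drawn along the cell boundaries, have logarithm
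\[
\tfrac12\sqrt{t/n}\;\xi_i+O(t).
\]
Here the errors are in probability, and the $\xi_i$ converge in law to independent standard Gaussian vectors. We use the same letters for the limits.

In an adapted system of lassos, a Dehn twist about a Jordan curve conjugates the enclosed lassos by the holonomy of the curve, and fixes the others. A fixed change of system alters the logarithms by $O(t)$ only. Let $\tau_L$ and $\tau_i$ be the twists about curves just inside $\partial L$ and $\partial S_i$. For a small constant $\beta>0$, put
\[
\Upsilon=\tau_L^a\circ\prod_i\tau_i^b,\qquad a=\lfloor2/\sqrt t\rfloor,\qquad b=\lfloor2\beta\sqrt{n/t}\rfloor .
\]
Pulling back by $\tau_L^a$ replaces $\xi_i$ by $\mathsf R\xi_i$ in the left cells, where $\mathsf R=\exp(\ad\,\zeta)$ and $\zeta=n^{-1/2}\sum\xi_i$. Pulling back next by $\tau_i^b$ rotates both cells of $S_i$ by $\exp(\beta\,\ad(\xi_i+\mathsf R\xi_i))$. Let $Y$ be the holonomy along the loop in the cell boundaries onto which $\Upsilon(\partial L)$ retracts. Then, in law,
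\begin{equation}\label{twist}
t^{-1/2}\log Y\longrightarrow\frac1{2\sqrt n}\sum_{i=1}^ne^{\beta\,\ad(\xi_i+\mathsf R\xi_i)}\mathsf R\xi_i .
\end{equation}

For a fixed rotation $\mathsf R$ of angle $\vartheta$, a summand has mean $\beta\,\E[\xi_1\times\mathsf R\xi_1]+O(\beta^2)$. This vector has length $2\beta|\sin\vartheta|+O(\beta^2)$. The law of large numbers holds uniformly in $\mathsf R\in SO(3)$, and the length of $\zeta$ lies in $[1,2]$ with a fixed positive probability. Fix $\beta$ small. For large $n$, the right side of \eqref{twist} then has length at least $c\sqrt n$ with probability at least $c$. So there is $t_0(n)>0$, independent of the shape of $S$, such that
\begin{equation}\label{anomaly}
0<\E\,\tfrac12\mathrm{Tr}\,Y<1-cnt\qquad\text{for }t\leq t_0(n).
\end{equation}

\emph{Step 2: realisation by a lattice.} Realise the twists by area-preserving twist maps, supported in thin annuli which cross transversally a bounded number of times. Keep $n$ and $t$ fixed, and let the annuli shrink towards $\partial L$ and the $\partial S_i$. The curves $\Upsilon(\partial L)$ approach the cell boundaries with bounded length and a fixed homotopy class. The connection is continuous, so their holonomies converge to $Y$. Thus \eqref{anomaly} holds for the holonomy along $\Upsilon(\partial L)$ itself, once the annuli are thin enough.

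Now use the sets $\Upsilon^{-1}(S_i)$ as faces. Since $\Upsilon$ preserves area, the connection attached to this lattice is the pull-back of the previous one by $\Upsilon$. Its holonomy around $\partial L$ therefore satisfies \eqref{anomaly}.

\emph{Step 3: many blocks.} Let $R$ be a square of side $\lambda\leq\frac14$. Take blocks of width $2n^{-1/2}$ and height $\lambda/M$, with $M\geq n$ so large that $t=2\lambda n^{-1/2}/M\leq t_0(n)$. Stack $M$ of them along the right side of $R$, with their left halves in $R$. Complete this to a lattice whose edges contain the rest of $\partial R$, and whose mesh tends to $0$ as $n\to\infty$.

Under the free law, $H=\Hol(\partial R)$ is a product of independent conjugation-invariant variables, and $M$ of them satisfy \eqref{anomaly}. Hence
\[
\big|\E\,\tfrac12\mathrm{Tr}\,H\big|\leq e^{-cntM}=e^{-2c\lambda\sqrt n}\longrightarrow0,
\]
so $\E|H-1|^2\to4$. On the union of $R$ and the blocks, the true law has a density with respect to the free law. This density is a normalised average of the heat kernel of the outer region, so it is at least some $c_0>0$ independent of $\lambda$. Under the true law, $\liminf\E|H-1|^2\geq4c_0$. The Yang--Mills value is $O(\lambda^2)$, and the two are incompatible for small $\lambda$.
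\end{proof}

\appendix

\section{Classical results in harmonic analysis}

We use the conventions of \cite{BCD}, so that $\Delta_j$ is supported in frequencies $|\xi|\leq\frac83\,2^j$. For (A1) and (A2) see \cite[Chapter 2]{BCD} and \cite[Chapter 2]{Tri}. For Young integration see \cite{FH}. All statements are in dimension two.

\begin{itemize}
\item[(A1)] The space $\cW^{s,p}$ embeds in $\cC^{s-2/p}$, and $\|f\|_{\cW^{s,p}}\leq C(\|f\|_{\cW^{s-1,p}}+\|\dd f\|_{\cW^{s-1,p}})$.

\item[(A2)] If $|s|<\gamma$, multiplication is continuous from $\cC^\gamma\times\cW^{s,p}$ to $\cW^{s,p}$. These spaces are locally invariant under smooth changes of coordinates.

\item[(A3)] An operator $L$ which is bounded on $\cC^\varepsilon$ and on $\cC^{-\varepsilon}$ satisfies $\|\Delta_jL\Delta_mf\|_\infty\leq C2^{-\varepsilon|j-m|}\|\Delta_mf\|_\infty$. It therefore preserves the classes $O(\sqrt j)$ and $o(\sqrt j)$. By (A2), this applies to changes of coordinates and to multiplication by H\"older functions.

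\item[(A4)] We say that $B=B_1\dd x+B_2\dd y$ \emph{has line integrals} if locally $B_1=\partial_xI_1$ and $B_2=\partial_yI_2$ for continuous functions $I_1,I_2$. We require $I_1$ to be uniformly H\"older in $x$, and $I_2$ in $y$, of every exponent below $1$. The horizontal increments of $I_1$ and the vertical increments of $I_2$ are determined by $B$. They define its integrals along segments, and the Young equation $\dd y=y\,\dd I$ defines its holonomies. Locally uniformly over paths $c$ made of at most four segments,
\[
\Hol(B,c)=1+\int_cB+O(\mathrm{length}(c)^{3/2}).
\]
Young integrals obey the product and chain rules. Hence this class of forms is stable under gauge transformations which are H\"older of every exponent below $1$, and holonomies transform in the usual way.
\end{itemize}

\end{document}
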